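# The hidden initial trace: classification of nonnegative solutions of superlinear heat equations at the Fujita exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the heat equation on a half-space with boundary condition $\partial_\nu u=u^p$, and the Fujita equation $\partial_tu=\Delta u+u^p$. We classify all nonnegative solutions when $p$ is below, at, or slightly above the critical exponent. Every solution is determined by its initial trace $\mu$ and a second measure $\lambda$, its *hidden trace*, which is carried by a set of zero capacity. Conversely, for every solvable $\mu$, every sufficiently small measure $\lambda$ of this kind occurs. For all $p>1$ we prove a corresponding result for small solutions, and we characterize the initial traces by a single testing condition.

## 1. Introduction

We study nonnegative solutions of

$$\text{(B)}\qquad \partial_tu=\Delta u\ \text{ in }\mathbb R^N_+,\qquad \partial_\nu u=u^p\ \text{ on }\partial\mathbb R^N_+,$$

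$$\text{(F)}\qquad \partial_tu=\Delta u+u^p\ \text{ in }\mathbb R^N,$$

where $N\ge1$ and $p>1$. The critical exponent is $p_*=1+1/N$ for (B) and $p_*=1+2/N$ for (F).

Widder's theorem puts the nonnegative solutions of the linear heat equation in bijection with a class of measures. A nonlinear version has to answer two questions. Which measures are initial traces? What are all the solutions with a given trace?

### 1.1 Previous results

*The first question.* For (B), Hisa and Ishige [HI] proved that the trace exists, and gave necessary conditions and separate sufficient conditions for solvability. For $p\ge p_*$ these match on model singularities, but not on general measures. For (F), Baras and Pierre [BP] found an exact but implicit dual criterion. Nguyen [Ng] and Diebou and Phuc [DP] characterized global solvability for $p>p_*$ by capacities, up to constants.

*The second question.* Much less is known here, even for (F).

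- For $p<p_*$ the problem is well posed in $L^1$ [BC].
- For $p$ between $p_*$ and the Sobolev exponent, Haraux and Weissler [HW] found a positive self-similar solution with zero trace.
- Uniqueness at $p=p_*$ was an open problem of Brezis and Cazenave [BC]. Miyamoto [Mi] proved it under an extra logarithmic bound.
- Torebek [To] recently showed that uniqueness fails at $p=p_*$. He constructed a positive solution with zero trace and proved it unique, up to scaling, among solutions with Gaussian concentration at one point. On bounded domains he also superposed finitely many such singularities on any bounded datum. He points out that this does not classify the solutions with zero trace.

For the absorption equation $\partial_tu=\Delta u-u^p$ there is a classification by fine traces [GV]. I know of no earlier classification for (B) or (F) with $p\ge p_*$, even for zero initial data.

### 1.2 Setting

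After even reflection in case (B), both problems read

$$\partial_tu-\Delta u=u^p\sigma\quad\text{in }\mathbb R^N,$$

where $\sigma$ is a measure on a subspace $\Sigma$.

- In case (F), $\Sigma=\mathbb R^N$, $\sigma$ is Lebesgue measure, and $\kappa=1$.
- In case (B), $\Sigma=\{x_N=0\}$, $\sigma=2\mathcal H^{N-1}|_\Sigma$, and $\kappa=1/2$.

Let $\bar x$ be the orthogonal projection of $x$ on $\Sigma$, and let $d(x)=|x-\bar x|$. Put

$$q=p-1,\qquad p'=\frac pq,\qquad \beta=\frac{Nq}2-\kappa=\frac N2(p-p_*),\qquad L=32(p+p'),$$

and $\Gamma_t(x)=(4\pi t)^{-N/2}e^{-|x|^2/4t}$. Measures on $\mathbb R^N$ are nonnegative Radon measures, and their convergence is vague convergence.

As in [HI], a *solution* on $(0,T)$ or $(0,T]$ is a continuous function $u\ge0$ such that, for all $\tau<t$ in that interval,

$$u(x,t)=\Gamma_{t-\tau}*u(\tau)(x)+\int_\tau^t\!\!\int\Gamma_{t-s}(x-z)\,u(z,s)^p\,d\sigma(z)\,ds.\tag{1.1}$$

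Every solution has a *trace* $\mu=\lim_{t\to0}u(t)\,dx$, and there is a minimal solution $u_\mu\le u$ with the same trace (Section 2). In case (B), a solution is even in $x_N$ exactly when its trace is even, and the even solutions are those of the half-space problem.

**Definition.** Let $u$ be a solution with trace $\mu$ that is bounded on $\Sigma\times[\tau,T]$ for every $\tau>0$. Put
$$V=\frac{u^p-u_\mu^p}{u-u_\mu},$$
with $V=pu^q$ where $u=u_\mu$. Let $\varphi$ be the solution, bounded for $t\geq\tau>0$, of the linear backward problem
$$-\partial_t\varphi-\Delta\varphi=V\varphi\,\sigma,\qquad\varphi(T)=1.$$
The *hidden trace* of $u$, normalized at time $T$, is

$$\lambda_T(u)=\lim_{t\to0}\,(u-u_\mu)(t)\,\varphi(t)\,dx .$$

The factor $u-u_\mu$ tends to zero as a measure. The factor $\varphi$ records how much its mass is amplified before time $T$.

A set is *polar* if it lies in $\Sigma$ and has zero Bessel capacity $C_{2\kappa/p,\,p'}$ in $\mathbb R^N$. A measure is *polar* if it is carried by a polar Borel set. For $p<p_*$ only the empty set is polar. For $p\ge p_*$ all countable subsets of $\Sigma$ are polar, and so are sufficiently thin Cantor sets.

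Finally, for a measure $\lambda$, define

$$g_\lambda(z,s)=s^\kappa\big(\Gamma_s*\lambda(z)\big)^q\quad(z\in\Sigma),\qquad W_\lambda(x,t)=\int_{t+d(x)^2}^Tg_\lambda(\bar x,s)\,\frac{ds}s,$$

with $W_\lambda(x,t)=0$ if $t+d(x)^2\ge T$.

### 1.3 New results

All statements hold for both (B) and (F).

**Theorem 1 (classification of all solutions).** *There is $\eta=\eta(N)>0$ such that for $1<p\le p_*+\eta$ the following holds, with constants $\theta,\varepsilon'>0$ depending only on $N$ and $p$. Let $\mu$ be the trace of some solution on $(0,T_0)$, let $0<T\le\theta T_0$, and set*
$$\mathcal P_T=\{\lambda\text{ polar}:\ g_\lambda(\cdot,2LT)\le\varepsilon'\text{ on }\Sigma\}.$$

1. *Every solution $u$ on $(0,T_0)$ with trace $\mu$ has a hidden trace $\lambda_T(u)\in\mathcal P_T$.*
2. *Two such solutions with the same hidden trace coincide on $(0,T_0)$.*
3. *Every $\lambda\in\mathcal P_T$ is the hidden trace of a solution on $(0,T]$ with trace $\mu$.*

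No assumption is made on the size, symmetry, decay or singular set of $u$ or $\mu$.

For general $p$, call a solution *$\delta$-small* if it is defined on $(0,LT]$ and satisfies $t^\kappa u^q\le\delta$ on $\Sigma\times(0,LT]$. Call a measure $\lambda$ *$\varepsilon$-admissible* if $g_\lambda\le\varepsilon(1+W_\lambda)$ on $\Sigma\times(0,2LT]$.

**Theorem 2 (small solutions, all exponents).** *For every $p>1$ there are $0<\varepsilon<\delta$ and $c,C>0$, depending only on $N$ and $p$, with the following properties.*

1. *Every $\delta$-small solution has a polar hidden trace. Among $\delta$-small solutions it is determined by its trace and its hidden trace.*
2. *If $u_\mu$ is $\varepsilon$-small and $\lambda$ is polar and $\varepsilon$-admissible, there is a $\delta$-small solution with trace $\mu$ and hidden trace $\lambda$.*
3. *A $\delta$-small solution with zero trace and hidden trace $\lambda$ satisfies, on $\mathbb R^N\times(0,T]$,*
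$$c\,\frac{\Gamma_{t/2}*\lambda(x)}{(1+W_\lambda(x,t))^{1/q}}\le u(x,t)\le C\,\frac{\Gamma_{2t}*\lambda(x)}{(1+W_\lambda(x,t))^{1/q}}.\tag{1.2}$$

The solutions in Theorem 1 turn out to be $\delta$-small. So for $p\le p_*+\eta$, formula (1.2) describes every solution with zero initial data near $t=0$.

The next theorem answers the first question. Let $\mu_I$ be the restriction of $\mu$ to $I$, and set

$$[\mu]_T=\sup_I\ \frac1{\mu(I)}\int_0^T\!\!\int(\Gamma_t*\mu_I)^p\,d\sigma\,dt,$$

where $I$ runs over half-open coordinate cubes with $\mu(I)>0$.

**Theorem 3 (characterization of traces, all exponents).** *Let $p>1$. If $\mu$ is the trace of a solution on $(0,T)$, then $[\mu]_T\le1/(p-1)$. Conversely, there is $c=c(N,p)>0$ such that if $[\mu]_{LT}\le c$, then $\mu$ is the trace of a solution on $(0,T)$. In particular, some positive multiple of $\mu$ is a trace if and only if $[\mu]_T<\infty$ for some $T$.*

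Theorem 3 is new chiefly for (B), where it closes the gap in [HI] up to constants. For (F) it is a local-in-time relative of the criteria in [Ng, DP].

**Corollary 4.**

(a) *If $p<p_*$, every solution is determined by its trace.*

(b) *If $p_*\le p\le p_*+\eta$, uniqueness fails for every solvable datum $\mu$. Each finite polar measure $\lambda$ of small mass gives a different local solution $u$ with $\|u(t)-u_\mu(t)\|_{L^1}\to0$ as $t\to0$. This solution is unbounded near every point of $\operatorname{supp}\lambda\times\{0\}$, which can be all of $\Sigma\times\{0\}$.*

(c) *Let $p\ge p_*$ in case (F), or $p_*\le p\le2$ in case (B). There is a positive solution such that, as $t\to0$,*
$$\|u(t)\|_{L^1}\to0,\qquad t^{\kappa/q}\|u(t)\|_{L^\infty}=O\big(|\log t|^{-1/q}\big).$$

In the range of Theorem 1, the solutions of Torebek and of Haraux and Weissler belong to the case where $\mu=0$ and $\lambda$ is a point mass. The constant $\eta$ is not computed, and I make no claim about the classification of large solutions when $p>p_*+\eta$.

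### 1.4 Method

The difference $w=u-u_\mu$ solves a linear equation with potential $V\sigma$. This potential is too singular at $t=0$ for the Cauchy problem to be well posed. The product $w\varphi$, however, solves a Fokker–Planck equation with a drift of size about $t^{-1/2}$, and that Cauchy problem is well posed. Given $\lambda$, we recover $V$ as the fixed point of a map that solves one equation backward in time and one forward. The equation for $\varphi^{p-1}$ then brings in Wolff potentials, and hence capacity.

Several ingredients come from elsewhere. Treating $u^{p-1}$ as a linear potential is a standard device for absorption equations [AM, GV]. Multiplication by $\varphi$ is Doob's transform. Gaussian bounds for singular drifts follow the perturbation method, as in [Zh]. Theorem 3 uses ideas from [BCa, KV, RS], and Lemma 6 uses the doubling argument of [PQS].

## 2. Preliminaries

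Constants $c,C$ depend only on $N$ and $p$ unless stated otherwise. **All constants, including smallness thresholds, can be chosen uniformly for $p$ in compact subsets of $(1,\infty)$.** We write $A\asymp B$ for $cB\le A\le CB$. The scaling $u\mapsto T^{\kappa/q}u(\sqrt T x,Tt)$ allows us to take $T=1$.

For $s<r<t$ put $\ell=(t-r)(r-s)/(t-s)$. Then

$$\Gamma_{t-r}(x-z)\Gamma_{r-s}(z-y)=\Gamma_{t-s}(x-y)\,\Gamma_\ell(z-z_0),\tag{2.1}$$

where $z_0$ does not depend on $z$. Since $\int\Gamma_t(x-z)\,d\sigma(z)=Ct^{\kappa-1}e^{-d(x)^2/4t}$, it follows that

$$\int\Gamma_{t-r}(x-z)\Gamma_{r-s}(z-y)\,d\sigma(z)\le C\ell^{\kappa-1}\Gamma_{t-s}(x-y).\tag{2.2}$$

Write $\mathcal Df(x,t)=\int_0^t\int\Gamma_{t-s}(x-z)f(z,s)\,d\sigma\,ds$. As $\tau\downarrow0$, the first term on the right of (1.1) decreases to a nonnegative solution of the heat equation. By Widder's theorem (see [Ar]) this limit is $\Gamma_t*\mu$ for a measure $\mu$. Hence

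$$u=\Gamma_t*\mu+\mathcal D(u^p).\tag{2.3}$$

Finiteness of $u$ at a later time gives $\mathcal D(u^p)(t)\to0$ in $L^1_{\rm loc}$. Thus $u(t)\,dx\to\mu$.

If (2.3) has a supersolution, its Picard iterates increase to the minimal solution $u_\mu$. If the supersolution is a solution $u$, then $u_\mu$ is continuous: both $u_\mu$ and $u-u_\mu=\mathcal D(u^p-u_\mu^p)$ are lower semicontinuous, and their sum is continuous. If the supersolution is finite, and bounded on $\Sigma$ away from $t=0$, continuity follows directly from (1.1).

By Gronwall's inequality, two solutions that agree at a positive time continue to agree as long as both are bounded on $\Sigma$.

## 3. Proof of Theorem 3

Necessity is a special case of the following lemma.

**Lemma 5.** *Let $u$ be a solution on $(0,T)$ with trace $\mu$, and let $\mu'\le\mu$ be finite. Then*
$$\int_0^T\!\!\int(\Gamma_t*\mu')^p\,d\sigma\,dt\le\frac{\mu'(\mathbb R^N)}q.$$

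*Proof.* Assume $\mu'\ne0$ and put $h=\Gamma_t*\mu'$, so that $0<h\le u$. The function $\Phi(h,u)=h^pu^{-q}$ is jointly convex. Mollify $u$, apply the chain rule, and pass to the limit. This gives
$$(\partial_t-\Delta)\Phi(h,u)\le\Phi_u(h,u)\,u^p\sigma=-qh^p\sigma$$
in distributions. Since $0\le\Phi\le h$, we can test with cutoffs $\zeta(x/R)$ and let $R\to\infty$. We obtain
$$q\int_\tau^t\!\!\int h^p\,d\sigma\,ds\le\int h(x,\tau)\,dx=\mu'(\mathbb R^N).\qquad∎$$

For sufficiency, suppose $[\mu]_L\le\epsilon$ and put $H(x,t)=\Gamma_{2t}*\mu(x)$.

**Step 1.** We show that
$$H^q\le C\epsilon t^{-\kappa}\quad\text{on }\Sigma\times(0,1].\tag{3.1}$$

Let $I$ have side $r\le2$ and centre on $\Sigma$. Restricting the testing integral to $I\times(r^2/2,r^2)$ gives
$$\mu(I)\le C\epsilon^{1/q}r^{N-2\kappa/q}.$$
Now let $I$ be a unit cube with arbitrary centre $x$. Restricting the integral to $B(\bar x,1)\times(L/2,L)$ gives
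$$\mu(I)\le C\epsilon^{1/q}e^{p'd(x)^2/L}\le C\epsilon^{1/q}e^{d(x)^2/32}.$$
To estimate $H(z,t)$ for $z\in\Sigma$, use the first bound on dyadic annuli in $|y-z|<1$. Use the second in $|y-z|\ge1$, where $\Gamma_{2t}(z-y)\le Ce^{-|z-y|^2/16}$. This proves (3.1).

**Step 2.** We show that $\mathcal D(H^p)\le C\epsilon H$ for $t\le1$.

Fix $t$ and tile $\mathbb R^N$ by cubes $I_j$ of side $\sqrt t$ and centre $x_j$. Put $H_j(\cdot,s)=\Gamma_{2s}*\mu_{I_j}$ and $B_j=B(x_j,2\sqrt{Nt})$. By Hölder's inequality,
$$H(z,s)^p\le C\sum_j\big(1+|z-x_j|/\sqrt t\big)^{(N+1)q}H_j(z,s)^p.$$
If $s\le t/2$ and $z\notin B_j$, comparison of the Gaussians gives
$$\big(1+|z-x_j|/\sqrt t\big)^{N+1}H_j(z,s)\le CH(z,t).$$
We apply (3.1) to these terms, and apply it directly to $H(z,s)$ when $s>t/2$. For $z\in\Sigma$ and $s<t$ this yields
$$H(z,s)^p\le C\epsilon t^{-\kappa}H(z,s)+C\,\mathbf 1_{\{s\le t/2\}}\sum_j\mathbf 1_{B_j}(z)H_j(z,s)^p.$$

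By (2.2), $\mathcal DH\le Ct^\kappa H$, which handles the first term. For $s\le t/2$, $z\in B_j$ and $y\in I_j$ we have $\Gamma_{t-s}(x-z)\le C\Gamma_{2t}(x-y)$. The testing condition therefore bounds the contribution of the $j$-th summand by
$$C\epsilon\,\mu(I_j)\inf_{y\in I_j}\Gamma_{2t}(x-y)\le C\epsilon H_j(x,t).$$
Summing over $j$ proves the claim.

Since $\Gamma_t*\mu\le2^{N/2}H$, the function $2^{N/2+1}H$ is a supersolution of (2.3) when $\epsilon$ is small. By (3.1) it is bounded on $\Sigma$ away from $t=0$, so a solution exists. The last assertion of the theorem follows from $[k\mu]_T=k^q[\mu]_T$. ∎

## 4. Near the critical exponent, every solution starts small

**Lemma 6.** *Let $\epsilon>0$ and let $p$ range over a compact subset of $(1,\infty)$. There are $\beta_0,\theta_0>0$ such that, if $\beta\le\beta_0$, every solution on $(0,T_0)$ satisfies $t^\kappa u^q\le\epsilon$ on $\Sigma\times(0,\theta_0T_0]$.*

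*Proof.* Suppose $t_0^\kappa u(z_0,t_0)^q>\epsilon$ with $z_0\in\Sigma$ and $t_0\le\theta_0T_0$. To a point $(z,t)$ associate
$$M=u(z,t),\qquad\tau=\vartheta M^{-q/\kappa},\qquad Z=\big(\Sigma\cap\bar B(z,\sqrt\tau)\big)\times[t-\tau,t].$$
Start from $(z_0,t_0)$, and move to a point of $Z$ where $u>2M$ whenever there is one. The numbers $\tau$ decrease geometrically, and their sum is at most $t_0/2$ if $\vartheta=\vartheta(\epsilon)$ is small. The points stay in a compact set, so the process stops at a point $(z,t)$ with $u\le2M$ on $Z$.

Write (1.1) at $(z,t)$, starting from time $t-\tau$. The contribution of $Z$ is at most
$$C\tau^\kappa M^p=C\vartheta^\kappa M\le M/2$$
if $\vartheta$ is small. For $|x-z|\le\sqrt{N\tau}$ we have $\Gamma_\tau(z-y)\le C\Gamma_{2\tau}(x-y)$ for all $y$, and
$$\Gamma_r(z-y)\le C\Gamma_{r+\tau}(x-y)\qquad(0<r\le\tau,\ |y-z|\ge\sqrt\tau).$$
So the remaining terms of (1.1) are at most $Cu(x,t+\tau)$. Hence $u(x,t+\tau)\ge cM$ for these $x$.

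Restart at time $t+\tau$ and rescale so that $\tau=1$. We obtain a solution that lives for a time at least $1/\theta_0-2$. Its trace is at least $c(\epsilon)\mathbf 1_I\,dx$, where $I$ is a unit cube with centre $z\in\Sigma$. For $s\ge1$ we have $\Gamma_s*\mathbf 1_I\ge cs^{-N/2}$ on $B(z,\sqrt s)$. Lemma 5 now gives
$$\int_1^{1/\theta_0-2}s^{-1-\beta}\,ds\le C(\epsilon).$$
This is false for all $\beta\le\beta_0$ if first $\theta_0$ and then $\beta_0$ are chosen small. ∎

Applied to time translates, the lemma also shows that these solutions are bounded on $\Sigma\times[t_1,t_2]$ whenever $0<t_1<t_2<T_0$.

## 5. Linear theory

From now on $T=1$.

### 5.1 Weights

In case (B), gradients may have a logarithmic singularity on $\Sigma$. We therefore put $\omega(x,t)=\log(e+\sqrt t/|x_N|)$ in case (B), and $\omega=1$ in case (F). From $\omega^2\le C+C(\sqrt t/|x_N|)^{1/2}$ we get

$$\int\Gamma_\ell(z-y)\,\omega(z,r)^k\,dz\le C(r/\ell)^{k/8}\qquad(k=1,2,\quad0<\ell\le2r).\tag{5.1}$$

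For Borel vector fields $b$ on $\mathbb R^N\times(0,1)$ and $\gamma\in\{0,1/8\}$, let
$$\|b\|_\gamma=\sup\ t^{1/2+\gamma}|b|/\omega.$$
For a time-dependent signed measure $f$, let $\mathcal Gf(\cdot,s)=\int_s^1\Gamma_{r-s}*f(r)\,dr$. Then

$$|f|\le r^{-1-\gamma}\omega^2\,dz+r^{-\kappa-\gamma}\,d\sigma\quad\Longrightarrow\quad\|\nabla\mathcal Gf\|_\gamma\le C,\quad|\mathcal Gf|\le Cs^{-1/8}.\tag{5.2}$$

Indeed, by (5.1), the first part of $f$ contributes to the gradient at most
$$C\int_s^1(r-s)^{-3/4}r^{-3/4-\gamma}\,dr\le Cs^{-1/2-\gamma}.$$
This also covers the second part in case (F). In case (B) the second part contributes at most
$$C\int_s^1(r-s)^{-1}e^{-y_N^2/8(r-s)}r^{-1/2-\gamma}\,dr\le Cs^{-1/2-\gamma}\omega(y,s).$$
The bound on $\mathcal Gf$ and its continuity follow from the same estimates without the factor $(r-s)^{-1/2}$.

Call $v$ *regular* on $[\tau,t]$, where $\tau>0$, if it is bounded and continuous on $\mathbb R^N\times[\tau,t]$ and $|\nabla v|/\omega$ is bounded there. Regular distributional solutions of the equations below satisfy Duhamel's formula, by uniqueness of bounded solutions of the heat equation. They obey the product and chain rules by mollification, since $\omega\in L^2_{\rm loc}$.

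### 5.2 Small drifts

Put $q_1=\min(q,1)$. Fix $a\in(1,2)$ so close to $1$ that $1/a\ge(1-q_1)a+q_1/2$. Hölder's inequality then gives, for every measure $\lambda$,

$$\Gamma_{at}*\lambda\le C(\Gamma_{t/a}*\lambda)^{1-q_1}(\Gamma_{2t}*\lambda)^{q_1}.\tag{5.3}$$

**Lemma 7.** *There is $\varepsilon_*>0$ such that every $b$ with $\|b\|_0\le\varepsilon_*$ has a kernel $Q_b(x,t;y,s)$, $0\le s<t\le1$, with the following properties. It is a continuous probability density in $x$, it satisfies the Chapman–Kolmogorov identity, and:*

(a) $c\,\Gamma_{(t-s)/a}(x-y)\le Q_b\le C\,\Gamma_{a(t-s)}(x-y)$.

(b) $|\nabla_yQ_b|\le C(t/s)^{1/8}(t-s)^{-1/2}\Gamma_{a(t-s)}(x-y)$ *for $s>0$.*

(c) *For two such fields,* $|Q_b-Q_{b'}|(x,t;y,0)\le Ct^{-1/8}\|b-b'\|_{1/8}\,\Gamma_{at}(x-y)$.

(d) *If $v$ is regular on $[s,t]$ and $-\partial_rv-\Delta v-b\cdot\nabla v=f\sigma$ with $f$ bounded, then*
$$v(y,s)=\int Q_b(x,t;y,s)v(x,t)\,dx+\int_s^t\!\!\int Q_b(z,r;y,s)f(z,r)\,d\sigma\,dr.$$

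*Proof.* **Construction.** Put
$$\mathcal K_bv(y,s)=\int_s^t\!\!\int\Gamma_{r-s}(z-y)\,b\cdot\nabla v(z,r)\,dz\,dr.$$
Let $Q^0=\Gamma_{t-s}(x-y)$ and $Q^{n+1}=\mathcal K_bQ^n$, where $\mathcal K_b$ acts in the variables $(y,s)$. Set $Q_b=\sum_nQ^n$.

We claim that $|Q^n|$ and $|\nabla_yQ^n|$ satisfy the upper bounds in (a) and (b) with an extra factor $(C\|b\|_0)^n$. Use $\Gamma_r+\sqrt r\,|\nabla\Gamma_r|\le C\Gamma_{ar}$, (2.1) and (5.1). The induction step then reduces to

$$\int_s^tJ\,dr\le C,\qquad\int_s^t\frac{J\,dr}{\sqrt{r-s}}\le\frac{C(t/s)^{1/8}}{\sqrt{t-s}},\qquad\text{where }J=\frac{(t/\ell)^{1/8}}{\sqrt{r(t-r)}}.$$

On the upper half of $(s,t)$ we have $J\le Ct^{-3/8}(t-r)^{-5/8}$. On the lower half,
$$J\le Ct^{1/8}(t-s)^{-1/2}r^{-1/2}(r-s)^{-1/8}\le Ct^{-3/8}(r-s)^{-5/8}.$$
Both integral bounds follow, using $\int_s^\infty r^{-1/2}(r-s)^{-5/8}\,dr=Cs^{-1/8}$ for the second. This proves (b) and

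$$|Q_b-\Gamma_{t-s}(x-y)|\le C\varepsilon_*\Gamma_{a(t-s)}(x-y).\tag{5.4}$$

Times $r$ close to $t$ contribute uniformly little to these integrals. Continuity in $x$ therefore follows by induction and dominated convergence.

For $b\in C_c^\infty$, the series is the classical fundamental solution. It is nonnegative, has mass one, and satisfies the Chapman–Kolmogorov identity. A general $b$ is an almost everywhere limit of such fields with norm at most $2\varepsilon_*$. The three properties pass to the limit by dominated convergence.

**The lower bound in (a).** Fix a large $R$. If $\varepsilon_*$ is small in terms of $R$, then (5.4) gives $Q_b\ge\frac12\Gamma_{t-s}(x-y)$ for $|x-y|\le(R+2)\sqrt{t-s}$.

For general $x,y$, put $D=|x-y|/\sqrt{t-s}$ and $n=\lfloor D^2/R^2\rfloor+1$. Apply Chapman–Kolmogorov with $n$ equal time steps. Restrict the intermediate points to balls of radius $\sqrt{(t-s)/n}$ with centres equally spaced on the segment from $y$ to $x$. This gives
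$$Q_b\ge c_N^n\,(t-s)^{-N/2}\exp\Big(-\frac n4\big(D/\sqrt n+2\big)^2\Big)\ge c\,(t-s)^{-N/2}e^{-aD^2/4},$$
provided $R=R(N,a)$ is large.

**Part (c).** Telescoping the series gives
$$(Q_b-Q_{b'})(x,t;y,0)=\int_0^t\!\!\int Q_{b'}(z,r;y,0)\,(b-b')\cdot\nabla_zQ_b(x,t;z,r)\,dz\,dr.$$
Now use (a), (b), (2.1), (5.1), and $\int_0^tr^{-1/8}J\,dr=Ct^{-1/8}$ for $s=0$.

**Part (d).** Duhamel's formula reads $v=v_0+\mathcal K_bv$, where $v_0$ is the asserted expression with $Q^0$ in place of $Q_b$. Iterate this identity. The remainder $\mathcal K_b^nv$ tends to zero by (5.2), and Fubini's theorem identifies the sum. ∎

### 5.3 Singular potentials

Let $\mathcal V$ be the set of Borel functions $V$ on $\Sigma\times(0,1]$ with $0\le V\le\varepsilon_0t^{-\kappa}$. It is complete for the metric
$$\operatorname{dist}(V,V')=\sup\ t^{\kappa+1/8}|V-V'|.$$
For $V\in\mathcal V$, let $\varphi_V$ be the unique solution of $\varphi=1+\mathcal G(V\varphi\sigma)$ that is bounded on each time interval $[\tau,1]$, $\tau>0$. Put $\psi_V=\log\varphi_V\ge0$ and $b_V=\nabla\psi_V$.

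**Lemma 8.** *If $\varepsilon_0$ is small, then $(2+q)\|b_V\|_0\le\varepsilon_*$ and*

$$\|b_V-b_{V'}\|_{1/8}+\sup\ t^{1/8}|\psi_V-\psi_{V'}|\le C\operatorname{dist}(V,V'),\tag{5.5}$$

$$|\psi_V(x,t)-\psi_V(y,t)|\le C\big(1+|x-y|/\sqrt t\big).\tag{5.6}$$

*Moreover, with $b=b_V$,*

$$\psi_V(x,t)=\int_t^1\!\!\int Q_b(z,s;x,t)\,V(z,s)\,d\sigma\,ds,\tag{5.7}$$

$$\varphi_V(x,t)^q=1+q\int_t^1\!\!\int Q_{(1-q)b}(z,s;x,t)\,(V\varphi_V^q)(z,s)\,d\sigma\,ds.\tag{5.8}$$

*Proof.* By (5.2) with $\gamma=0$, the map $b\mapsto\nabla\mathcal G(|b|^2+V\sigma)$ is a contraction on a ball $\|b\|_0\le C\varepsilon_0$. Let $b$ be its fixed point and put $\psi=\mathcal G(|b|^2+V\sigma)$. Then $\psi$ is regular, $b=\nabla\psi$, and
$$-\partial_t\psi-\Delta\psi-b\cdot\nabla\psi=V\sigma,\qquad\psi(1)=0.$$
The chain rule shows that $e^\psi=\varphi_V$. It also shows that $\chi=e^{q\psi}$ solves
$$-\partial_t\chi-\Delta\chi-(1-q)\,b\cdot\nabla\chi=qV\chi\,\sigma.$$
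Lemma 7(d) now gives (5.7) and (5.8).

Apply (5.2) with $\gamma=1/8$ to the difference of two fixed point equations. It bounds the left side of (5.5) by
$$C\varepsilon_0\|b_V-b_{V'}\|_{1/8}+C\operatorname{dist}(V,V'),$$
and the first term can be absorbed.

For (5.6), integrate $|b|\le Ct^{-1/2}\omega$ along a path from $x$ to $y$. In case (B), use two vertical segments and a horizontal segment at distance at least $\sqrt t$ from $\Sigma$. ∎

For $s>0$, let $P_V(x,t;y,s)$ be the fundamental solution of $\partial_t-\Delta-V\sigma$, defined by its Neumann series in $V$. By (2.2), the $n$-th term is at most $C(s)^n(n!)^{-\kappa}\Gamma_{t-s}(x-y)$. So the series converges, and $P_V\ge\Gamma_{t-s}(x-y)$.

Suppose $w\ge0$ is bounded on $\Sigma\times[\tau,1]$ for each $\tau>0$. Iteration shows that Duhamel's formula for $w$ with source $Vw\sigma$ is equivalent to

$$w(x,t)=\int P_V(x,t;y,\tau)\,w(y,\tau)\,dy\qquad(0<\tau<t\le1).\tag{5.9}$$

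For a measure $\lambda$ put
$$\rho_{V,\lambda}(x,t)=\int Q_{2b_V}(x,t;y,0)\,d\lambda(y).$$
By Lemma 7(a),

$$c\,\Gamma_{t/2}*\lambda\le\rho_{V,\lambda}\le C\,\Gamma_{2t}*\lambda.\tag{5.10}$$

**Lemma 9.** *Let $V\in\mathcal V$. The finite nonnegative solutions of (5.9) are exactly the functions $w=\rho_{V,\lambda}/\varphi_V$ with $\rho_{V,\lambda}$ finite. As $t\to0$,*
$$w\varphi_V\,dx\to\lambda,\qquad w\,dx\to m\lambda.$$
*Here $m$ is the decreasing limit, as $t\downarrow0$, of*
$$m_t(y)=\int\frac{Q_{2b_V}(x,t;y,0)}{\varphi_V(x,t)}\,dx,\qquad\text{and}\qquad m_t(y)\asymp\frac1{\varphi_V(y,t)}.\tag{5.11}$$

*Proof.* Write $\varphi=\varphi_V$ and $Q=Q_{2b_V}$. For $f\in C_c^\infty$, the function $\zeta(y,s)=\int P_V(x,t;y,s)f(x)\,dx$ is regular and solves the same backward equation as $\varphi$. Hence $v=\zeta/\varphi$ solves $-\partial_sv-\Delta v-2b_V\cdot\nabla v=0$. Lemma 7(d) and continuity in $x$ give

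$$Q(x,t;y,s)=\frac{\varphi(x,t)\,P_V(x,t;y,s)}{\varphi(y,s)}\qquad(s>0).$$

Thus (5.9) says that $\rho=w\varphi$ satisfies
$$\rho(x,t)=\int Q(x,t;y,\tau)\,\rho(y,\tau)\,dy.$$
By Chapman–Kolmogorov, $\rho_{V,\lambda}$ has this property.

Conversely, let $\rho$ have this property. Taking $(x,t)=(0,1)$ shows that $\int e^{-|y|^2}\rho(y,\tau)\,dy$ is bounded for $\tau\le1/2$. Let $\lambda$ be a limit point of $\rho(\tau)\,dy$ as $\tau\to0$. Chapman–Kolmogorov and Lemma 7(a),(b) give
$$\sup_y|Q(x,t;y,\tau)-Q(x,t;y,0)|\le C(t)\,\tau^{3/8}\qquad(\tau\le t/2).$$
For $t\le1/16$, the upper Gaussian bound makes large $|y|$ uniformly negligible. Hence $\rho=\rho_{V,\lambda}$ for such $t$, and then for all $t$ by Chapman–Kolmogorov.

As $t\to0$, the probability densities $Q(\cdot,t;y,0)$ concentrate at $y$ with Gaussian tails. Therefore $\rho_{V,\lambda}\,dx\to\lambda$.

The function $Q(\cdot,\cdot\,;y,0)/\varphi$ solves (5.9), and $\int P_V\,dx\ge1$. So $m_t$ is nondecreasing in $t$. Since $\varphi\ge1$, the same concentration argument gives $w\,dx\to m\lambda$. Finally, the comparison in (5.11) follows from (5.6) and Lemma 7(a). ∎

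## 6. Wolff potentials

Put $K=L/2$. Since $s^{N/2}\Gamma_s$ is nondecreasing in $s$,

$$s\mapsto s^\beta g_\lambda(z,s)\quad\text{is nondecreasing.}\tag{6.1}$$

**Lemma 10.** *Suppose $g_\lambda(\cdot,K)\le1$ on $\Sigma$. Then, for all $V\in\mathcal V$ and all $b$ with $\|b\|_0\le\varepsilon_*$,*
$$1+\int_t^1\!\!\int Q_b(z,s;x,t)\,\rho_{V,\lambda}(z,s)^q\,d\sigma\,ds\asymp1+W_\lambda(x,t).$$

*Proof.* Let $X$ denote the double integral. Write $g(s)=g_\lambda(\bar x,s)$ and $\tau=t+d(x)^2$. By (6.1), $g\le C$ on $[1/4,K]$.

*Upper bound.* Since $K\ge\max(4,8q)$,
$$\Gamma_{2s}(z-y)\le Ce^{|z-\bar x|^2/16qs}\,\Gamma_{Ks}(\bar x-y).$$
Insert this in (5.10) and integrate in $z$. Using $t\le s$, we obtain
$$X\le C\int_t^1(s-t)^{\kappa-1}s^{-\kappa}e^{-\tau/8s}g(Ks)\,ds.$$
Let $s_1=\min(2\tau,1)$. For $s\le s_1$, (6.1) gives
$$s^{-\kappa}e^{-\tau/8s}g(Ks)\le Cs_1^{-\kappa}g(Ks_1).$$
For $s_1<s<1$ we have $s-t\ge s/2$. Using (6.1) once more,
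$$X\le Cg(Ks_1)+C\int_{s_1}^1g(Ks)\frac{ds}s\le C+C\int_{s_1}^1g(Ks)\frac{ds}s\le C\big(1+W_\lambda(x,t)\big).$$

*Lower bound.* If $\tau\ge1/4$, then $W_\lambda(x,t)\le C$. Otherwise, let $s\ge2\tau$ and $z\in\Sigma\cap B(\bar x,\sqrt s)$. Then $Q_b(z,s;x,t)\ge cs^{-N/2}$ and $\rho_{V,\lambda}(z,s)\ge c\,\Gamma_{s/4}*\lambda(\bar x)$. Hence
$$X\ge c\int_{2\tau}^1g(s/4)\frac{ds}s\ge cW_\lambda(x,t)-C.$$
Together with $X\ge0$, this proves the lemma. ∎

**Lemma 11.** *Suppose $g_\lambda(\cdot,K)\le1$. Then $E_\lambda=\{y:W_\lambda(y,0)=\infty\}$ is polar. If $\lambda$ is polar, it is carried by $E_\lambda$.*

*Proof.* By (6.1), $E_\lambda\subset\Sigma$. For $y\in\Sigma$, split $\Gamma_s*\lambda(y)$ into dyadic annuli. This shows that $y\in E_\lambda$ exactly when the Wolff potential
$$\mathbf W^\lambda(y)=\int_0^1\Big(\frac{\lambda(B(y,r))}{r^{N-2\kappa/q}}\Big)^q\frac{dr}r$$
is infinite. If $p<p_*$, this never happens and the only polar measure is zero.

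Let $p\ge p_*$. Both claims are local, so we may assume that $\lambda$ is finite. We use two standard facts [AH, Proposition 6.3.12 and Theorem 4.5.2]:

- $C_{2\kappa/p,p'}(\{\mathbf W^\lambda>A\})\le CA^{-1/q}\lambda(\mathbb R^N)$ for $A>0$.
- A finite measure $\lambda'$ with $\int\mathbf W^{\lambda'}d\lambda'<\infty$ has finite energy, by Wolff's inequality. It therefore vanishes on sets of zero capacity.

The first shows that $E_\lambda$ is polar. If $\lambda$ is polar, the second shows that its restriction to $\{\mathbf W^\lambda\le A\}$ is zero for every $A$. ∎

## 7. The nonlinear correspondence

For $A,w\ge0$ put
$$\mathcal F(A,w)=p\int_0^1(A+rw)^q\,dr,$$
so that $\mathcal F(A,w)\,w=(A+w)^p-A^p$. We have $w^q\le\mathcal F(A,w)\le p(A+w)^q$, and differentiation in $w$ gives

$$|\mathcal F(A,w)-\mathcal F(A,w')|\le C(A+w+w')^{q-q_1}\,|w^{q_1}-w'^{\,q_1}|.\tag{7.1}$$

Let $u\ge u_0$ be $\delta$-small solutions, where $p\delta\le\varepsilon_0$. Then $V=\mathcal F(u_0,u-u_0)$ belongs to $\mathcal V$, and $w=u-u_0$ solves (5.9). By Lemma 9, the measure
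$$\lambda(u,u_0)=\lim_{t\to0}w\varphi_V\,dx$$
exists, and $w=\rho_{V,\lambda}/\varphi_V$ with $\lambda=\lambda(u,u_0)$. The hidden trace is the case $u_0=u_\mu$.

**Proposition 12.** *There are $0<\varepsilon<\delta$ with the following properties.*

(a) *If $u\ge u_0$ are $\delta$-small and $\lambda=\lambda(u,u_0)$, then $g_\lambda(\cdot,K)\le1$, and $u$ is determined by $u_0$ and $\lambda$.*

(b) *If $u_0$ is $\varepsilon$-small and $\lambda$ is any $\varepsilon$-admissible measure, there is a $\delta$-small solution $u\ge u_0$ with $\lambda(u,u_0)=\lambda$.*

(c) *In (a), $u$ and $u_0$ have the same trace if and only if $\lambda$ is polar.*

*Proof.* We choose $\varepsilon_1$, then $\delta\le\varepsilon_1$, and then $\varepsilon$. The case $\lambda=0$ corresponds to $u=u_0$, so assume $\lambda\ne0$.

**Step 1: a contraction.** Fix an $\varepsilon_1$-small solution $u_0$ and a measure $\lambda$ with $g_\lambda(\cdot,K)\le1$. Write $\rho_V=\rho_{V,\lambda}$. On $\Sigma\times(0,1]$ define

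$$\Lambda=\Big(\frac{t^\kappa}{\varepsilon_1}\Big)^{1/q}\Gamma_{2t}*\lambda,\qquad\tilde w_V=\frac{\rho_V}{\max(\varphi_V,\Lambda)},\qquad\mathcal TV=\mathcal F(u_0,\tilde w_V).$$

By (5.10), $\tilde w_V^{\,q}\le C\varepsilon_1t^{-\kappa}$. Hence $0\le\mathcal TV\le C\varepsilon_1t^{-\kappa}$.

Let $V,V'\in\mathcal V$ and $D=\operatorname{dist}(V,V')$. By Lemma 7(a),(c), (5.5) and (5.3),
$$|\rho_V^{q_1}-\rho_{V'}^{q_1}|\le CDt^{-1/8}(\Gamma_{t/a}*\lambda)^{q_1-1}\,\Gamma_{at}*\lambda\le CDt^{-1/8}(\Gamma_{2t}*\lambda)^{q_1}.$$
Also by (5.5),
$$\big|\max(\varphi_V,\Lambda)^{-q_1}-\max(\varphi_{V'},\Lambda)^{-q_1}\big|\le\Lambda^{-q_1}|\psi_V-\psi_{V'}|\le CDt^{-1/8}\Lambda^{-q_1}.$$
Together these give
$$|\tilde w_V^{\,q_1}-\tilde w_{V'}^{\,q_1}|\le CDt^{-1/8}(\varepsilon_1t^{-\kappa})^{q_1/q}.$$
By (7.1), $\operatorname{dist}(\mathcal TV,\mathcal TV')\le C\varepsilon_1D$. Fix $\varepsilon_1$ so small that $\mathcal T$ is a contraction of $\mathcal V$ into itself. It then has exactly one fixed point.

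Steps 2 and 3 show that the cutoff $\Lambda$ is inactive in the two situations we need.

**Step 2: proof of (a).** Let $w=u-u_0$ and $V=\mathcal F(u_0,w)$. Since $w(1)=\rho_V(1)\ge c\,\Gamma_{1/2}*\lambda$, we have

$$\Gamma_s*\lambda\le C\,\Gamma_s*w(1)\le Cu(s+1)\tag{7.2}$$

for every $s\ge1$ such that $u(s+1)$ is defined. Thus $g_\lambda(\cdot,K)\le C\delta\le1$ if $\delta$ is small.

We claim that $g_\lambda(z,2t)\le C\delta\,\varphi_V(z,t)^q$ on $\Sigma\times(0,1]$. For $t\ge1/4$ this follows from (6.1) and $\varphi_V\ge1$. For $t<1/4$, Duhamel's formula and (5.6) give
$$\varphi_V(z,t)\ge\Gamma_{3t}*\varphi_V(4t)(z)\ge c\,\varphi_V(z,4t).$$
Therefore, by (5.10),
$$\Gamma_{2t}*\lambda(z)\le Cw(z,4t)\,\varphi_V(z,4t)\le C(\delta t^{-\kappa})^{1/q}\varphi_V(z,t).$$
This proves the claim.

If $\delta/\varepsilon_1$ is small, the claim gives $\Lambda\le\varphi_V$. Then $\tilde w_V=w$, so $V$ is the fixed point of $\mathcal T$. Thus $u_0$ and $\lambda$ determine $V$. They therefore determine $u=u_0+\rho_V/\varphi_V$ on $(0,1]$, and hence on $(0,L]$.

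**Step 3: proof of (b).** Admissibility gives $g_\lambda(\cdot,K)\le\varepsilon\le1$. Let $V$ be the fixed point of $\mathcal T$, and put $\chi=\varphi_V^q$. By Lemma 10, there is $c_1=c_1(N,p)>0$ such that

$$1+q\int_t^1\!\!\int Q_{(1-q)b_V}(z,s;x,t)\,\rho_V^q\,d\sigma\,ds\ge2c_1\big(1+W_\lambda(x,t)\big).\tag{7.3}$$

Take $\varepsilon\le c_1\varepsilon_1$. Since $W_\lambda$ is nonincreasing in $t$, admissibility gives
$$\Lambda^q\le c_1(1+W_\lambda)\quad\text{on }\Sigma\times(0,1].$$

Fix $\tau>0$, and let $\xi$ be the infimum of $\chi/(1+W_\lambda)$ over $\mathbb R^N\times[\tau,1]$. On this set $\chi\ge1$ and $W_\lambda$ is bounded, so $\xi>0$. On $\Sigma\times[\tau,1]$,
$$V\chi\ge\tilde w_V^{\,q}\chi=\rho_V^q\min(1,\chi/\Lambda^q)\ge\rho_V^q\min(1,\xi/c_1).$$
Insert this in (5.8) and use (7.3). We obtain $\xi\ge\min(2c_1,2\xi)$, which forces $\xi\ge2c_1$. As $\tau$ is arbitrary,
$$\chi\ge2c_1(1+W_\lambda),\qquad\text{and so}\qquad\varphi_V\ge\Lambda.$$

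Put $w=\rho_V/\varphi_V$ on $\mathbb R^N\times(0,1]$. On $\Sigma$ we now have $V=\mathcal F(u_0,w)$ and
$$t^\kappa w^q\le\frac{C\,g_\lambda(\cdot,2t)}{1+W_\lambda(\cdot,t)}\le C\varepsilon.$$
By Lemma 9, $w$ satisfies Duhamel's formula with source $Vw=(u_0+w)^p-u_0^p$. That formula and (5.10) show that $w$ is continuous. Thus $u=u_0+w$ is a solution on $(0,1]$, and $w\varphi_V\,dx\to\lambda$.

On $\Sigma\times[1,L]$ we have
$$\Gamma_{t-1}*u(1)\le u_0(t)+C\,\Gamma_{t+1}*\lambda\le C\varepsilon^{1/q}.$$
For small $\varepsilon$, Picard iteration extends $u$ to $(0,L]$, with twice this bound on $\Sigma\times[1,L]$ and with $u\ge u_0$. The extension is $\delta$-small if $\varepsilon/\delta$ is small.

**Step 4: proof of (c).** Let $w$ and $V$ be as in Step 2. By Lemma 9, the traces of $u$ and $u_0$ differ by $m\lambda$.

Suppose $\lambda$ is polar. Since $V\varphi_V^q\ge w^q\varphi_V^q=\rho_V^q$, formula (5.8) and Lemma 10 give $\varphi_V^q\ge c(1+W_\lambda)$. By (5.11), $m=0$ on $E_\lambda$. Lemma 11 then gives $m\lambda=0$.

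Conversely, suppose $m\lambda=0$. Let $\nu=\lambda(u,0)$ be the measure associated with $u$ and the zero solution. By (a), $g_\nu(\cdot,K)\le1$. Moreover $u\le\rho_{u^q,\nu}$, so
$$V\le pu^q\le p\,(\rho_{u^q,\nu})^q.$$
Formula (5.7) and Lemma 10 give $\psi_V\le C(1+W_\nu)$. By (5.11), $m>0$ outside $E_\nu$. Hence $\lambda$ is carried by $E_\nu$, which is polar by Lemma 11. ∎

## 8. Proofs of the main results

**Proof of Theorem 2.** Parts 1 and 2 are Proposition 12 with $u_0=u_\mu$.

If $\mu=0$, then $u_\mu=0$ and $V=u^q$. So $V\varphi_V^q=\rho_{V,\lambda}^q$, and (5.8) and Lemma 10 give $\varphi_V^q\asymp1+W_\lambda$. Estimate (1.2) now follows from $u=\rho_{V,\lambda}/\varphi_V$ and (5.10). ∎

**Proof of Theorem 1.** We choose all constants uniformly for $p\in[p_*,p_*+1]$, and separately for each $p<p_*$. Let $\varepsilon$ be as in Theorem 2.

First, admissibility is automatic when $\beta\le\varepsilon$. By (6.1) we can fix $\varepsilon'$ so that $g_\lambda(\cdot,2L)\le\varepsilon'$ implies $g_\lambda\le\varepsilon$ on $\Sigma\times[1,2L]$. Property (6.1) also says that $-s\,\partial_sg_\lambda\le\beta g_\lambda$. Integrating from $s<1$ to $1$ gives
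$$g_\lambda(z,s)\le g_\lambda(z,1)+\beta W_\lambda(z,s)\le\varepsilon\big(1+W_\lambda(z,s)\big).$$
So every $\lambda\in\mathcal P_1$ is $\varepsilon$-admissible.

Next, apply Lemma 6 with a number $\epsilon$ much smaller than $\varepsilon$ and $\varepsilon'$. Set
$$\theta=\frac{\theta_0}{2L+1},\qquad\eta=\min\Big(1,\frac{2\beta_0}N,\frac{2\varepsilon}N\Big),$$
where $\eta$ is defined using the constants for $[p_*,p_*+1]$.

Let $p\le p_*+\eta$ and $1=T\le\theta T_0$. Every solution $u$ on $(0,T_0)$ then satisfies $t^\kappa u^q\le\epsilon$ on $\Sigma\times(0,2L+1]$. In particular, $u$ and $u_\mu$ are $\varepsilon$-small. By Theorem 2, $u$ has a polar hidden trace $\lambda$. By (7.2), $g_\lambda(\cdot,2L)\le C\epsilon\le\varepsilon'$. This proves part 1.

Two solutions with the same trace and hidden trace agree on $(0,1]$ by Theorem 2. By the remark after Lemma 6, they are bounded on $\Sigma$ over compact time intervals. Hence they agree on $(0,T_0)$, which is part 2.

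Part 3 follows from Theorem 2(2) and the admissibility proved above. ∎

**Proof of Corollary 4.**

(a) For $p<p_*$ the only polar measure is zero, so Theorem 1(2) applies.

(b) Every finite polar measure of sufficiently small mass lies in $\mathcal P_T$. For the corresponding solution, Lemma 9 gives
$$\|u(t)-u_\mu(t)\|_{L^1}=\int m_t\,d\lambda\to\int m\,d\lambda=0.$$
Suppose $u$ is bounded near $(y_0,0)$. Then so is $V$, and (5.7) shows that $\psi_V$ is bounded near $(y_0,0)$. Hence $m>0$ near $y_0$. Since $m\lambda=0$, we get $y_0\notin\operatorname{supp}\lambda$. A sum of point masses on a countable dense subset of $\Sigma$ is polar and has support $\Sigma$.

(c) The assumption on $p$ ensures that $\alpha=N-2\kappa/q$ lies in $[0,\dim\Sigma]$. Choose a compact set $E\subset\Sigma$ carrying a measure $\lambda$ with $\lambda(B(y,r))\asymp r^\alpha$ for $y\in E$ and $r\le1$. A point, a self-similar Cantor set, or a cube of $\Sigma$ will do.

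Then $g_\lambda$ is bounded, and $W_\lambda(\cdot,0)=\infty$ on $E$. After multiplication by a small constant, $\lambda$ is $\varepsilon$-admissible, and it is polar by Lemma 11. Theorem 2 gives a positive solution with zero trace, and $\|u(t)\|_{L^1}\to0$ as in (b).

Let $t$ be small. If $x$ is within distance $t^{1/4}$ of $E$, then $W_\lambda(x,t)\ge c|\log t|$, while $\Gamma_{2t}*\lambda\le Ct^{-\kappa/q}$. Otherwise $\Gamma_{2t}*\lambda(x)\le Ce^{-c/\sqrt t}$. In both cases (1.2) gives the stated bound. ∎
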